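\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rmq}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\T{\mathbb T}\def\A{\mathbb A}

\begin{document}

\title{Chaotic plane sections of centrally symmetric surfaces of genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every smooth triply periodic surface of genus three which is a level set of an even function, we prove that the directions with chaotic plane sections form a set of Hausdorff dimension at most $2-\varepsilon$, where $\varepsilon>0$ is an absolute constant. No genericity is assumed. This settles the conjecture of Novikov and Maltsev for these surfaces, among them the Schwarz P surface and the Fermi surface $\cos z_1+\cos z_2+\cos z_3=0$.

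The quotient by the central symmetry is non-orientable. Exchanging its one-sided curves by quasi-flips, we obtain an explicit map on four lengths, and we bound the dimension of each individual slice of its set of surviving orbits.
\end{abstract}

\maketitle

\section{Introduction}

The plane sections of triply periodic surfaces were brought into topology by Novikov \cite{N}, because they are the semiclassical orbits of an electron in a magnetic field. Zorich and Dynnikov showed that unbounded sections usually follow straight strips governed by an integer plane \cite{Z,D1,D2}. The remaining directions of planes are called \emph{chaotic}. Novikov and Maltsev conjectured that they are rare \cite{MN}. In the form recorded in \cite{AHS2}, the conjecture says that for \emph{every} surface they form a set of Hausdorff dimension smaller than two. Chaos imposes an equation on the direction, but on the most studied surfaces symmetry makes this equation hold identically, and the chaotic set is a fractal. For the polyhedron $\{4,6\,|\,4\}$ this fractal is made of Rauzy gaskets. It has measure zero by De Leo and Dynnikov \cite{DD}, and dimension smaller than two by Avila, Hubert and Skripchenko \cite{AHS1}. For $\cos z_1+\cos z_2+\cos z_3=0$, the published evidence for the bound on the dimension is numerical \cite{DL}.

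The closest earlier work is that of Dynnikov, Hubert, Mercat, Paris-Romaskevich and Skripchenko \cite{DHMPS}, announced in \cite{PR}. The chaotic symmetric foliations of genus three form the \emph{Novikov gasket} in a three-dimensional space of parameters, and they prove that it has measure zero. A given surface only sees a two-dimensional slice of that space, so no statement about almost all parameters can apply to it. Some planar slices do lie in the closure of the gasket, and under renormalisation the slice of a given surface can come arbitrarily close to them. This is the difficulty we have to overcome.

One of our moves resembles the quasi-flip of Dupont and Palesi \cite{DP}, whose name we borrow. On a non-orientable surface, a flip is usually a pair of commuting flips in the double cover. Where this description fails, they still perform an exchange, by admitting one-sided closed curves among the coordinates. A similar exchange occurs on the quotient of the periodic surface by its central symmetry, with closed leaves in place of arcs and transverse measures in place of $\lambda$-lengths. In Proposition \ref{prop:tree} we encode a chaotic foliation by a tree whose four legs end at one-sided curves, and in Proposition \ref{prop:T} we compute its evolution under flips and quasi-flips. The encoding is a form of Dynnikov's interval identification systems \cite{D3}, whose symmetric case was studied by Skripchenko \cite{Sk}. We expect the resulting map to be closely related to the renormalisation of \cite{DHMPS}.

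We prove in Theorem \ref{thm:slice} that every $C^1$ slice with irrational tangent planes meets the surviving orbits of this map in dimension at most $2-\varepsilon$. Away from ten special planes, a slice loses a definite part of its area at each scale. Near one of them it loses nothing, but the integer forms which are almost tangent to the slice then keep their size. We deduce that a long stay near a special plane is either preceded by a comparable amount of loss or is itself improbable.

Finally, we prove in Theorem \ref{thm:main} that the chaotic directions of every smooth symmetric surface of genus at most three have Hausdorff dimension at most $2-\varepsilon$. Corollary \ref{cor:cos} gives the same bound for the full angular diagram of the tight-binding dispersion law.

\section{Preliminaries}

\subsection{Symmetric surfaces}
A \emph{symmetric surface} is a set $M=F^{-1}(0)$ in $\T^3=\R^3/\Z^3$, where $F$ is a smooth even function and $0$ is a regular value. Its \emph{genus} is the sum of the genera of its components. We call $\{F<0\}$ \emph{black} and $\{F>0\}$ \emph{white}, and we lift these sets to $\R^3$ without changing notation.

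For $H\in\R^3\setminus\{0\}$, the \emph{height} of $z$ is $H\cdot z$. A \emph{plane} always means a level set of the height. The components of the plane sections of a level of $F$ are its \emph{trajectories}. An unbounded trajectory is \emph{chaotic} if its projection to $\T^3$ lies in no embedded two-torus. The direction $H$ is chaotic for $M$ if $M$ has such a trajectory. It is \emph{totally irrational} if $H\cdot u\ne0$ for all nonzero $u\in\Z^3$.

\begin{defi}
A totally irrational direction is \emph{critical} if, for every $\lambda>0$, all components of the plane sections of $\{F\le-\lambda\}$ and of $\{F\ge\lambda\}$ are bounded.
\end{defi}

By compactness, their diameters are then bounded in terms of $\lambda$. We use the following theorem, see also \cite[Section 2]{DMN}.

\begin{theorem}[Dynnikov \cite{D1,D2}]\label{thm:dyn}
Let $H$ be totally irrational. If one level of $F$ has a chaotic trajectory, then no other level has an unbounded trajectory. In particular, if $H$ is chaotic for $M$, then it is critical.
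\end{theorem}

\subsection{Ordinary directions}
Let $z_m$ be the points of $M$ at which a plane is tangent, and let $h_m=H\cdot z_m$. The direction $H$ is \emph{ordinary} if it is totally irrational, all tangencies are non-degenerate, and
$$h_m-h_n\notin H\cdot\Z^3\quad(m\ne n),\qquad h_m\notin H\cdot\Q^3 .$$

\begin{lem}\label{lem:ord}
The directions which are not ordinary have Hausdorff dimension at most one.
\end{lem}
\begin{proof}
The directions which are not totally irrational fill countably many great circles. The critical values of the Gauss map have dimension at most one \cite[3.4.3]{Fe}. Near a regular value, $h_m$ is a smooth function of $H$, homogeneous of degree one, with gradient $z_m$. The gradient of $h_m-h_n-H\cdot u$, for $u\in\Z^3$, does not vanish. That of $h_m-H\cdot u$, for $u\in\Q^3$, vanishes only when $H$ is normal to $M$ at $u$. So each of these countably many equations defines a curve of directions, up to finitely many points.
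\end{proof}

For an ordinary direction there is no connection between distinct saddles. A saddle therefore either has a closed separatrix loop, which persists when $H$ is perturbed, or has four unbounded separatrices. In the second case we call it \emph{essential}. Cutting $M$ along compact trajectories, capping with discs and applying the Poincar\'e--Hopf formula shows that a surface of genus at most three has at most four essential saddles.

\section{Trees associated with symmetric surfaces}

In this section $H$ is ordinary and critical.

\subsection{Islands}
Surround each tangency by a closed disc in its plane. Take a small disc for an extremum or an essential saddle, and a small neighbourhood of the filled loops for any other saddle. The boundary of the disc meets $M$ in four points for an essential saddle, and in at most two points otherwise. Thicken the discs to thin cylinders, disjoint in $\T^3$ and permuted by $z\mapsto-z$.

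Outside the cylinders, the section at height $t$ varies with $t$ by an isotopy. The non-essential cylinders have no effect on how the black pieces outside them are connected. In the cylinder of an essential saddle $z_m$, the two black boundary arcs are joined by a \emph{neck} exactly when $\epsilon_m(h_m-t)>0$, for a sign $\epsilon_m$. We call this number the \emph{depth} of the neck.

\begin{lem}\label{lem:neck}
No compact trajectory crosses the side of an essential cylinder. Hence no bounded black component contains a neck, and no closed black curve passes exactly once through a neck.
\end{lem}
\begin{proof}
Given such a trajectory, move the plane towards the saddle of that cylinder. The trajectory stays compact as it passes through non-essential cylinders, so it eventually runs into an essential saddle. This saddle then has a closed separatrix, which is absurd. For the last assertion, the curve would enclose a white component adjacent to the neck, and the boundary of this component would be a forbidden trajectory.
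\end{proof}

\begin{defi}
For small $\eta>0$, cut all necks of depth less than $\eta$. The pieces into which the unbounded black components fall are the \emph{$\eta$-islands}. We denote by $\Gamma_\eta$ the space of $\eta$-islands of all planes modulo $\Z^3$, with the length element $|dt|$.
\end{defi}

\begin{prop}\label{prop:graph}
The space $\Gamma_\eta$ is a finite graph. For $\eta$ outside a discrete set it is trivalent, with one vertex of height $h_m-\epsilon_m\eta$ for each essential saddle. Its total length tends to $0$ with $\eta$.
\end{prop}
\begin{proof}
For small $\lambda$, the sections of $\{F\le-\lambda\}$ have the same pieces outside the cylinders as the black sections, and they contain all necks of depth at least $\eta$. So the islands are uniformly bounded. An island varies continuously with $t$ until it meets a neck of depth exactly $\eta$. There it merges with another island, distinct from it by Lemma \ref{lem:neck}. The same lemma shows that an island cannot pass into a bounded black component as $t$ varies. This gives the graph.

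Fix $\eta_0$. The length of $\Gamma_\eta$ is $\int_{\Gamma_{\eta_0}}|dt|/N_\eta$, where $N_\eta$ is the number of $\eta_0$-islands in the $\eta$-island through the given point. As $\eta\to0$, $N_\eta$ increases to infinity.
\end{proof}

The symmetry $z\mapsto-z$ acts on $\Gamma_\eta$ and fixes no vertex. Let $G_\eta$ be the quotient.

\begin{prop}\label{prop:tree}
There are at least four essential saddles. If there are exactly four, $\pm z_1$ and $\pm z_2$, then $G_\eta$ is a tree with two trivalent vertices, a central edge and four legs. Its five lengths are independent rational linear forms in $H$, $h_1-\epsilon_1\eta$ and $h_2-\epsilon_2\eta$. Moreover
\begin{equation}\label{eq:rel}
\epsilon_1h_1+\epsilon_2h_2=H\cdot u_0,
\end{equation}
where $u_0\in\Q^3$ depends only on these forms.
\end{prop}
\begin{proof}
Suppose that the homology of each component of $\Gamma_\eta$ has image of rank at most two in $H_1(\T^3)$. Then, on each lift of a component, one of finitely many nonzero integer covectors has bounded oscillation. For small $\lambda>0$, the large components of the sections of $\{F<\lambda\}$ are obtained by joining islands along necks. Each of these necks can be slid in height to a vertex of $\Gamma_\eta$, so it joins two islands of the same lift. These components therefore lie in strips of bounded width. But the components of $\{F\ge\lambda\}$ are uniformly bounded, so $\{F<\lambda\}$ contains Jordan curves around arbitrarily large discs. This is a contradiction.

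Some component thus has first Betti number at least three, and hence at least four vertices. If there are four essential saddles, $\Gamma_\eta$ is connected and $H_1(\Gamma_\eta)$ injects into $\Z^3$. The symmetry acts on it by $-1$, so $G_\eta$ is a tree. The end of a leg is an island symmetric about a point of $\frac12\Z^3$. The lengths are differences of heights, and so are rational forms in the five stated variables. They determine the heights of the cycles of $\Gamma_\eta$, hence $H$, and then the heights of the vertices. So they are independent.

Finally, the total length of $G_\eta$ is continuous in $\eta$ and has the form $2\eta-\epsilon_1h_1-\epsilon_2h_2+H\cdot u_0$. Letting $\eta\to0$ gives \eqref{eq:rel}.
\end{proof}

\subsection{Flips and quasi-flips}
Assume from now on that there are four essential saddles. At a vertex, the two half-edges formed by the merging islands are \emph{small} and the third is \emph{large}. As $\eta$ decreases at unit speed, small half-edges shrink and large ones grow at unit speed. Two edges of $G_\eta$ never vanish together: by \eqref{eq:rel}, this would give a nontrivial rational relation between $H$ and $h_1$.

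\begin{lem}\label{lem:flip}
When an edge vanishes, the tree changes as follows.
\begin{enumerate}
\item \emph{(Flip.)} The central edge is replaced by one which is large at both ends. Each new vertex carries the formerly large leg of one old vertex and the small leg of the other, and all four legs become small.
\item \emph{(Quasi-flip.)} A leg is replaced by a large leg at the same vertex, and the other two half-edges there become small.
\end{enumerate}
\end{lem}
\begin{proof}
A vanishing edge of $\Gamma_\eta$ consists of islands $X$ which merge with an island $Y$ at one end and with an island $Y'$ at the other. Once the two heights have crossed, both necks are present between them, and the new edge consists of the islands $Y\cup X\cup Y'$. These split into $Y\cup X$ and $Y'$ at one end, and into $Y$ and $X\cup Y'$ at the other. For the central edge this is (1). For a leg, the symmetry preserves the edge and exchanges $Y$ with $Y'$, which gives (2).
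\end{proof}

\begin{rmq}
The outer boundary of a symmetric island covers a one-sided curve of the quotient of the surface by $\pm1$. A flip lifts to two commuting moves in $\Gamma_\eta$. A quasi-flip does not, since the edge is its own image, and it exchanges one such one-sided curve for another. As in \cite{DP}, admitting this second move is what allows the process to continue at every edge.
\end{rmq}

\section{The exchange map}

\subsection{Definition}
Let $x=(a,b\,|\,c,d)$ have positive entries, called \emph{legs}, with $a<b$ and $c<d$. Put
$$P=b-a,\quad Q=d-c,\quad c=jP+p,\quad a=kQ+q,\quad p^*=P-p,\quad q^*=Q-q,$$
where $j,k$ are integers, $0\le p<P$ and $0\le q<Q$. We define $Tx=(p,q^*\,|\,q,p^*)$, with each pair rearranged in increasing order. The total length $S=a+b+c+d$ becomes $P+Q=S-2(a+c)$.

A \emph{branch} of $T$ is a choice of $j$, $k$ and the two rearrangements. It acts by a matrix of $\mathrm{GL}_4(\Z)$ whose inverse has non-negative entries. This inverse sends every positive vector, ordered or not, to an ordered vector with the given $j$ and $k$. Every branch sends $r=(1,1\,|-1,-1)$ to $\pm r$.

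The \emph{excess} of a leg is its length minus the sum of the other three. The \emph{special forms} are the four legs, the four excesses and $P\pm Q$, up to sign. Their coefficients are $0$ or $\pm1$, and $|v(r)|\le2$ for each of them.

\begin{lem}\label{lem:special}
A positive excess of $x$ is also an excess of $Tx$. If $v$ is special and $|v(x)|<\min(P,Q)$, then $v$ is special in the coordinates of $Tx$.
\end{lem}
\begin{proof}
Up to exchanging the two pairs, the forms in question are $a$, $P-Q$ and $b-a-c-d=P-Q-2c$. In the first case $k=0$ and $a=q$. In the second, $P-Q=(p-q^*)-(q-p^*)$. In the third, $P>c$, so $j=0$ and the form equals $p^*-p-q-q^*$.
\end{proof}

\begin{defi}
The vector $x$ \emph{survives} if every $T^nx$ has positive legs, distinct within each pair, and no positive excess.
\end{defi}

\begin{prop}\label{prop:T}
Let $H_0$ be ordinary and critical, with four essential saddles. There are a sign and a rational linear isomorphism $(H,s)\mapsto LH+sr$ onto $\R^4$ such that $x(H)=LH\pm h_1(H)r$ survives for every ordinary critical $H$ near $H_0$ with four essential saddles.
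\end{prop}
\begin{proof}
Consider a tree at the moment of a flip, with legs $(a,b\,|\,c,d)$. The first pair shrinks for a time $a$, and then a quasi-flip occurs. From then on the central half-edge at this vertex is small, the two legs have total length $P$, and after a further time $t$ the large one has length $t\bmod P$. The second pair behaves in the same way. So the central edge vanishes at time $a+c$, when the large legs have lengths $p$ and $q$. By Lemma \ref{lem:flip}, the legs at the next flip are $Tx$.

For $H_0$, a flip must occur because the total length tends to zero. Fix $\eta$ just after one. For $H$ as in the statement the essential saddles are the same, since loops persist. The graph $\Gamma_\eta$ has the same combinatorics, since its islands are bounded. Define $x(H)$ by adding half the length of the central edge to each leg. Increasing $\epsilon_1h_1$ or $\epsilon_2h_2$ by $s$ changes this vector by $-sr/2$ or $sr/2$ respectively. Proposition \ref{prop:tree} now gives the formula for $x(H)$.

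No nonzero integer form vanishes at $x(H)$, because $H$ is ordinary. The total lengths of the $T^nx(H)$ tend to zero by Proposition \ref{prop:graph}. By Lemma \ref{lem:special}, no excess is ever positive.
\end{proof}

\subsection{Twists}
The condition $a+c<\min(P,Q)$ defines a single branch, the \emph{twist}. It acts by
$$(a,c,P,Q)\longmapsto(c,\,a,\,Q-a-c,\,P-a-c).$$
It permutes the forms $a$, $c$, $P-Q$ up to sign, and it cannot be repeated forever. If $x$ has no positive excess, then $|P-Q|\le2(a+c)$. If moreover its branch is not the twist, then
\begin{equation}\label{eq:base}
S\le6(a+c),\qquad S(Tx)\le\tfrac23S(x).
\end{equation}

\section{Slices of the set of surviving vectors}

\begin{theorem}\label{thm:slice}
There is an absolute constant $\varepsilon\in(0,1)$ with the following property. Let $(H,s)\mapsto LH+sr$ be a linear isomorphism onto $\R^4$, let $h$ be $C^1$ and homogeneous of degree one near $H_0$, and put $x(H)=LH+h(H)r$. Assume that $x(H_0)$ survives and that no nonzero integer form vanishes on the image of $dx(H_0)$. Then the directions near $H_0$ for which $x(H)$ survives have Hausdorff dimension at most $2-\varepsilon$.
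\end{theorem}

The proof occupies this section. The symbols $\lesssim$, $\asymp$ and $O$ involve absolute constants, unless they carry a subscript. We shall fix a small absolute constant $\delta$, then a large absolute constant $\ell$, and put $K=e^{2\ell}$. Last we fix $\kappa>0$, small in terms of $\ell$ and of the slice.

Replacing $x$ by an iterate, we assume that the branch of $x(H_0)$ is not the twist. Since $S(r)=0$, we may identify $H$ with the class of $x(H)$ in $\R^4/\R r$, and directions with points of the affine plane $\A=\{S=1\}$. Shrinking the neighbourhood of $H_0$ and then extending, we assume that on all of $\A$
$$x(H)=x(H_0)+\Lambda(H-H_0)+g(H)r,\qquad\Lambda=dx(H_0),$$
where $g$ is $\kappa$-Lipschitz.

\subsection{The tree of words}
A point $H$ \emph{passes through} a word $\sigma$ in the branches if $x(H)$ survives, its orbit begins with $\sigma$, and the next branch is not the twist. We only consider points passing through the empty word, called the \emph{root}. Words through which such a point passes are \emph{nodes}. A node $\sigma'$ \emph{descends} from $\sigma$ if it is $\sigma$ followed by a word whose first branch is not the twist. It is a \emph{child} of $\sigma$ if all the later branches are twists. This makes the nodes into a tree.

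Let $x_\sigma(H)$ be the image of $x(H)$ under the matrix of $\sigma$. Write $H=\sum_i(x_\sigma)_i\,l_i$ with $l_i\in\R^4/\R r$ the images of the basis vectors, and put $w_i=S(l_i)$. Then $l_a+l_b=l_c+l_d$, and we denote this vector by $l$. Set $U=U_\sigma=S(l)$ and $|\sigma|=\log U$. Under one branch, the four vectors become
\begin{equation}\label{eq:l}
l_b+jl,\quad l_b+(j+1)l,\quad l_d+kl,\quad l_d+(k+1)l.
\end{equation}
In particular $U$ increases. The \emph{length} of the segment from $\sigma$ to a descendant $\sigma'$ is $|\sigma'|-|\sigma|$.

\begin{lem}\label{lem:basic}
Let $\sigma'$ descend from $\sigma$ along a segment of length $m$.
\begin{enumerate}
\item If $H$ passes through $\sigma$, then $S\asymp a+c\asymp1/U$ at $x_\sigma(H)$.
\item The matrix giving $x_\sigma$ in terms of $x_{\sigma'}$ has norm $O(e^m)$, and its inverse has norm $O(e^{3m})$. The segment has $O(m+1)$ edges.
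\item If $\sigma'$ is a child of $\sigma$ and $H$ passes through $\sigma'$, then $\min(P,Q)\gtrsim e^{-m}/U$ at $\sigma$ and before each of the intermediate twists.
\end{enumerate}
\end{lem}
\begin{proof}
We have $1=U(a+c)+w_bP+w_dQ$ with $w_b,w_d\le U$, so (1) follows from \eqref{eq:base}.

For (2), take any ordered positive vector $y$ at $\sigma'$ without positive excess. Its preimage at $\sigma$ satisfies \eqref{eq:base}, so it has total length $O(e^m|y|)$. Such vectors fill a fixed open cone, which bounds the matrix. Its determinant is $\pm1$, which bounds the inverse. The number of edges is controlled by (1) and \eqref{eq:base}.

For (3), the sum of the two shorter legs after the first step is at most $\min(p+p^*,q+q^*)$. Twists preserve this sum, and at $\sigma'$ it is comparable to $e^{-m}/U$. Before a twist, $\min(P,Q)$ exceeds it.
\end{proof}

For each node choose a point $H_\sigma$ passing through it, taking $H_0$ for the root. Let $\bar x_\sigma(H)$ be the image of $x(H_\sigma)+\Lambda(H-H_\sigma)$ under the matrix of $\sigma$. Choose an affine coordinate $\zeta\in\R^2$ on $\A$, centred at $H_\sigma$, in which $U\bar x_\sigma$ is an isometric embedding. Let $\alpha(\sigma)$ be the area in $\A$ of the ellipse $\{|\zeta|\le1\}$.

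\begin{lem}\label{lem:ellipse}
This ellipse has diameter $O(1/U)$, and its width is at least $U^{-4}$ times a constant depending on the slice. Consequently $U(x_\sigma-\bar x_\sigma)$ is $r$ times an $O(\kappa)$-Lipschitz function of $\zeta$ vanishing at $0$.
\end{lem}
\begin{proof}
Choose $C$ such that $|l_i\wedge l_{i'}|\le C(w_i+w_{i'})$ at the root. These inequalities give $|l_b\wedge l|,|l_d\wedge l|\le CU$, so they are preserved by \eqref{eq:l} with the same $C$. (Estimates of this kind go back to work on Pisot matrices, see \cite{AD}.) By Lemma \ref{lem:basic}(1), $|l_i\wedge H_\sigma|\lesssim1$, that is, $|l_i-w_iH_\sigma|\lesssim1$. A vector $\xi=\sum\xi_il_i$ tangent to $\A$ equals $\sum\xi_i(l_i-w_iH_\sigma)$, so $|\xi|\lesssim\max|\xi_i|$. This bounds the diameter. The bound on the width follows from Lemma \ref{lem:basic}(2) applied at the root.
\end{proof}

In particular, $U|x_\sigma(H)-x_\sigma(H_\sigma)|\asymp|\zeta|$. So an ellipse $D_\sigma=\{|\zeta|\le C\}$, with $C$ absolute, contains all points passing through $\sigma$. By Lemma \ref{lem:basic}(2), the ellipses of all descendants of $\sigma$ lie in a bounded dilate of $D_\sigma$.

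\begin{lem}\label{lem:pack}
For any family of nodes with $|\sigma|\in[n,n+1)$, the sum of the $\alpha(\sigma)$ is at most a constant times the area of the union of the $D_\sigma$.
\end{lem}
\begin{proof}
At $x_\sigma(H_\sigma)$, one of $a,c$ is at least $S/12$. Add $tr$ with $|t|\in[S/100,S/50]$, choosing the sign which lengthens the other one. For $|\zeta|$ below an absolute constant, all legs of $x_\sigma(H)+tr$ are then positive and comparable to $e^{-n}$. We obtain a set of vectors $x(H)+tr$ of volume $\asymp e^{-n}\alpha(\sigma)$ in the coordinates $(H,t)$. Their orbits begin with $\sigma$, up to the last rearrangement.

An orbit has all legs comparable to $e^{-n}$ only $O(1)$ times, since each such step divides $S$ by a definite factor. So these sets have bounded overlap. They lie above $\bigcup D_\sigma$ in a slab $|t|\lesssim e^{-n}$.
\end{proof}

A linear form $v$ on $\R^4$ is transported along words, and $|v|_\sigma$ denotes its largest coefficient in absolute value in the coordinates $x_\sigma$. Let $V_\sigma$ be the hyperplane spanned by the image of $\bar x_\sigma$, and let $\|v\|_\sigma$ be the norm of the restriction of $v$ to $V_\sigma$. It is comparable to the supremum of $U|v(\bar x_\sigma)|$ on $D_\sigma$.

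The hyperplane at the root is irrational and does not contain $r$. Hence there is $c_0>0$ such that $\|v\|\ge c_0$ at the root for all nonzero integer forms with $|v(r)|\le2$. We take $\kappa$ much smaller than $c_0$ and $1/K$.

\begin{lem}\label{lem:strip}
Assume that $v(r)=0$, or that $|v(r)|\le2$ and $\|v\|_\sigma$ exceeds a large constant times $\kappa$. In a bounded dilate of $D_\sigma$, the set where $U|v(x_\sigma)|\le\rho$ has area $O(\rho\,\alpha(\sigma)/\|v\|_\sigma)$.
\end{lem}
\begin{proof}
The function $Uv(x_\sigma)$ of $\zeta$ is affine, up to an error whose Lipschitz constant is much smaller than $\|v\|_\sigma$. Either its slope in some fixed direction is $\gtrsim\|v\|_\sigma$, or its absolute value is $\gtrsim\|v\|_\sigma$ on the whole ellipse.
\end{proof}

\subsection{Open nodes}
\begin{defi}
An edge is \emph{short} if its length is at most $\ell$, and \emph{long} otherwise. A node is \emph{flat} if one of its special forms has $\|v\|_\sigma\le1/K$. A short edge leaving a flat node is a \emph{flat edge}. A node is \emph{open} if it is not flat and some short edge leaves it.
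\end{defi}

\begin{lem}\label{lem:hole}
Let $\sigma$ be open. There is a subset of $\A$ of area $\gtrsim_\ell\alpha(\sigma)$ on which all legs of $x_\sigma(H)$ are positive and $\asymp_\ell1/U$, and on which $\lim_nS(T^nx(H))\asymp_\ell1/U$.
\end{lem}
\begin{proof}
Consider a point following a short edge from $\sigma$. By Lemma \ref{lem:basic}, three of its legs are $\gtrsim e^{-\ell}/U$. The fourth is non-negative and, as a form, has norm greater than $1/K$ on $V_\sigma$. Since $\kappa$ is small, a small motion in $V_\sigma$ gives a unit vector $\hat x\in V_\sigma$ with all entries $\gtrsim_\ell1$.

Let $\sum y_ix_i=0$ be an equation of $V_\sigma$. The cone of non-negative vectors in $V_\sigma$ contains $e_i$ whenever $y_i=0$. It contains $|y_{i'}|e_i+|y_i|e_{i'}$ whenever $y_iy_{i'}<0$. Fix $\gamma>0$ much smaller than $1/K$. If none of these vectors has an excess of at least $\gamma$ times its total length, then $y$ is, up to scale, within $O(\gamma)$ of a vector $(\pm1,\pm1,\pm1,\pm1)$ with both signs. Of these seven hyperplanes, six are defined by special forms, and are excluded because $\sigma$ is not flat. The seventh is $a+b=c+d$. It contains $(9,29\,|\,18,20)$, whose image $(1,18\,|\,1,2)$ has a positive excess, as do the images of nearby vectors.

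In every case $V_\sigma$ contains a non-negative unit vector with an excess $\gtrsim_\ell1$, either at once or after one step. Add a small multiple of $\hat x$ and rescale to the image of $\bar x_\sigma$. On a disc of radius $\gtrsim_\ell1$ in the coordinate $\zeta$ around the resulting point, all legs and this excess are $\asymp_\ell1/U$. The same holds for $x_\sigma$, because $\kappa$ is small. The excess persists by Lemma \ref{lem:special}, and bounds the limit from below. We discard the null set on which some iterate is undefined.
\end{proof}

\begin{prop}\label{prop:open}
There is $\varepsilon_1>0$, depending only on $\ell$, such that the sum of $\alpha(\sigma)$ over the nodes with $|\sigma|\in[N,N+1)$ and at least $n$ open ancestors is $O_\ell(e^{-\varepsilon_1n})\,\alpha(\mathrm{root})$.
\end{prop}
\begin{proof}
The sets of Lemma \ref{lem:hole} have overlap $O_\ell(1)$ over all open nodes. Indeed, the limit of $S$ determines $|\sigma|$ up to $O_\ell(1)$, and we conclude as in Lemma \ref{lem:pack}. The sets belonging to $\sigma$ and its descendants lie in a dilate of $D_\sigma$ by a factor $O_\ell(1)$. So the sum of $\alpha$ over the open nodes among them is at most $C_\ell\,\alpha(\sigma)$.

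We finish as in the John--Nirenberg inequality. Let $s_n$ be the sum of $\alpha$ over the open nodes with exactly $n$ open proper ancestors. Then $\sum_{m\ge n}s_m\le C_\ell s_n$, so these tails decrease geometrically. Now apply Lemma \ref{lem:pack} to the descendants of each node counted in $s_{n-1}$.
\end{proof}

\subsection{Improbable segments}
\begin{defi}
A segment from $\sigma$ to $\sigma'$, of length $m\ge20\ell$, is \emph{narrow} if some special form $v$ of $\sigma'$ satisfies $|v|_\sigma\le e^{m/10}$, and either $\|v\|_\sigma>1/K$ or $\sigma$ is the root. A segment is \emph{improbable} if it is narrow or is a single long edge.
\end{defi}

\begin{lem}\label{lem:improbable}
For each node $\sigma$, the sum of $\alpha(\sigma')$ over the improbable segments from $\sigma$ to $\sigma'$ with length in $[m,m+1)$ is $O(e^{-m/10}\alpha(\sigma))$. At the root, the constant may depend on $c_0$.
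\end{lem}
\begin{proof}
By Lemma \ref{lem:pack}, it suffices to bound the area of the union of the $D_{\sigma'}$.

For a narrow segment, $U|v|\lesssim e^{-m}$ on $D_{\sigma'}$, where $U=U_\sigma$. There are $O(e^{4m/10})$ possible forms. By Lemma \ref{lem:strip}, each accounts for an area $O(Ke^{-m}\alpha(\sigma))$, with $1/c_0$ in place of $K$ at the root. As $K\lesssim e^{m/10}$, this is enough. (Such sums over integer forms are familiar from quantitative non-divergence \cite{KM}.)

For a long edge, let $P,Q$ be the values at $x_\sigma(H_{\sigma'})$, and let $n$ be the number of twists in the edge.

Suppose first that $P+Q\le e^{-m/10}/U$. At $\sigma'$ the forms $P$ and $Q$ have coefficients $O(n+1)$, while $(n+1)/U_{\sigma'}\lesssim P+Q$. So both forms are $O(e^{-m/10}/U)$ on $D_{\sigma'}$. Both vanish on $r$. One of them has norm $\gtrsim1$ on $V_\sigma$, because they are independent. Lemma \ref{lem:strip} applies to it.

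Suppose next that $P+Q>e^{-m/10}/U$, and say $Q\ge P$. Then $k\lesssim e^{m/10}$. After the first step, the two shorter legs and the difference of the two longer ones are forms with bounded coefficients at $\sigma'$, by the formula for the twist. Define $(v_1,v_2)$ according to which legs are the shorter ones:
$$\{p,p^*\}:\ (P,\,q-q^*),\qquad\{q,q^*\}:\ (Q,\,q),\qquad\{p,q\}:\ (P-Q,\,q),\qquad\{p^*,q^*\}:\ (P-Q,\,q^*).$$
Both forms are $O(e^{-m}/U)$ on $D_{\sigma'}$. Moreover $v_1(r)=0$, $1\le|v_2(r)|\le2$ and $|v_2|_\sigma\lesssim e^{m/10}$.

If $\|v_1\|_\sigma\ge e^{-m/2}$, Lemma \ref{lem:strip} gives an area $O(e^{-m/2}\alpha(\sigma))$. Otherwise $V_\sigma$ contains a vector within $O(e^{-m/2})$ of $r$, and so $\|v_2\|_\sigma\gtrsim1$. Each of the $O(e^{m/10})$ possible forms $v_2$ then gives an area $O(e^{-m}\alpha(\sigma))$.
\end{proof}

\begin{prop}\label{prop:improbable}
Let $\delta_1>0$, and let $\ell$ be large in terms of $\delta_1$. Consider the nodes with $|\sigma|\in[N,N+1)$ whose path from the root contains non-overlapping improbable segments of total length at least $\delta_1N$. The sum of their $\alpha(\sigma)$ is at most $e^{-\delta_1N/20}$ times a constant depending on the slice.
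\end{prop}
\begin{proof}
There are $n\le(N+1)/\ell$ segments. Record the integer parts of $|\cdot|$ at their endpoints. The number of records is $\exp O(N\log\ell/\ell)$. For each record, apply Lemma \ref{lem:improbable} along the segments and Lemma \ref{lem:pack} between them. This bounds the sum by $e^{O(n)}e^{-\delta_1N/10}$ times a constant depending on the slice.
\end{proof}

\subsection{Flat edges}
The \emph{price} of an edge which is not flat is the larger of $\ell$ and its length. Flat edges have price zero. Let $W(I)$ be the total price of a segment $I$.

\begin{prop}\label{prop:flat}
There is an absolute constant $\delta>0$ such that, for large $\ell$, every flat edge is the last edge of a segment $I$ which is narrow or has length at most $(W(I)+\ell)/\delta$. Moreover, $W(I)\ge\ell$ unless $I$ starts at the root.
\end{prop}
\begin{proof}
We first examine one flat edge from $\sigma$ to $\sigma'$, with a special form $v'$ such that $\|v'\|_\sigma\le1/K$. At a point passing through $\sigma'$ we have $|v'|\lesssim e^{-2\ell}/U_\sigma$. By Lemmas \ref{lem:basic}(3) and \ref{lem:special}, $v'$ is still special at $\sigma'$. Comparing suprema on the two ellipses gives
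$$\|v'\|_{\sigma'}\lesssim e^\ell(\|v'\|_\sigma+\kappa)\lesssim e^{-\ell}.$$
So if $\sigma'$ is flat, it is flat for this same form and for no other, since two distinct special forms cannot both be small on a hyperplane.

Now let $v$ be any form with $\|v\|_\sigma\le|v|_\sigma/K$. Both $v$ and $v'$ are close to multiples of the equation of $V_\sigma$. Hence $v=\theta v'+v''$ with $|v''|_\sigma\lesssim|v|_\sigma/K$. Transporting this decomposition along the edge, we find
\begin{equation}\label{eq:slow}
|v|_{\sigma'}=\bigl(1+O(e^{-\ell})\bigr)|v|_\sigma.
\end{equation}

Take the given flat edge, leaving a node $\tau$, and let $v$ be the special form for which $\tau$ is flat. Let $\beta$ be the last ancestor of $\tau$ with $\|v\|_\beta>|v|_\beta/K$, or the root if there is none. Let $I$ run from $\beta$ to the end of the given edge, and let $m$ be its length. If all edges of $I$ are flat, the first paragraph shows that $\beta$ is flat for $v$, so that $\beta$ is the root. This proves the last assertion.

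We now follow $v$ backwards along $I$. By Lemma \ref{lem:basic}(2), an edge which is not flat changes $\log|v|$ by at most a constant times its price, and the first edge changes it by $O(\ell)$ if it is flat. Formula \eqref{eq:slow} applies to every other flat edge. Since $|v|=1$ at the end of $I$,
$$\log|v|_\beta\le C\bigl(W(I)+\ell\bigr)+Ce^{-\ell}(m+1).$$
Take $\delta=1/(20C+20)$. If $W(I)+\ell\le\delta m$, then $m\ge20\ell$ and the right-hand side is at most $m/10$. So $I$ is narrow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slice}]
Consider the path from the root to a node with $|\sigma|\in[N,N+1)$, and let $W$ be its price. Cover its flat edges by a minimal family of the segments of Proposition \ref{prop:flat}. This family splits into two families of non-overlapping segments. In each of them, the segments which are not narrow have total length at most $(2W+\ell)/\delta$. Moreover, $W$ is at most the total length of the long edges plus $\ell$ times the number of open ancestors.

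So there is an absolute $\delta_1>0$ such that, for large $N$, one of two things happens. Either the path has at least $\delta_1N/\ell$ open nodes, or it contains non-overlapping improbable segments of total length at least $\delta_1N$. Fix $\ell$ as required by Proposition \ref{prop:improbable}. Together with Proposition \ref{prop:open}, this gives an absolute $\varepsilon_2\in(0,1)$ such that
$$\sum_{|\sigma|\in[N,N+1)}\alpha(\sigma)\le C'e^{-\varepsilon_2N},$$
where $C'$ depends on the slice.

Every surviving direction near $H_0$ passes through infinitely many nodes, and so lies in infinitely many $D_\sigma$. By Lemma \ref{lem:ellipse}, $D_\sigma$ is covered by at most $C''\alpha(\sigma)U^8$ squares of side $U^{-4}$. With $\varepsilon=\varepsilon_2/8$, the sum of the $(2-\varepsilon)$-th powers of their sides, over all nodes, is at most a constant times
$$\sum_\sigma\alpha(\sigma)\,U_\sigma^{4\varepsilon}<\infty.$$
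The surviving directions therefore have zero Hausdorff measure in dimension $2-\varepsilon$.
\end{proof}

\section{Dimension of the set of chaotic directions}

\begin{theorem}\label{thm:main}
There is an absolute constant $\varepsilon>0$ such that, for every symmetric surface of genus at most three, the chaotic directions form a set of Hausdorff dimension at most $2-\varepsilon$. For a symmetric surface of any genus, the same bound holds for the ordinary chaotic directions with at most four essential saddles.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:ord}, the second statement implies the first. Let $H_0$ be an ordinary chaotic direction with at most four essential saddles. It is critical by Theorem \ref{thm:dyn}, and has exactly four essential saddles by Proposition \ref{prop:tree}. By Proposition \ref{prop:T}, the vector $x(H)=LH\pm h_1(H)r$ survives for all such directions near $H_0$.

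The gradient of $h_1$ at $H_0$ is $z_1$, which does not lie in $\Q^3$ because $H_0$ is ordinary. An integer form $v$ vanishing on the image of $dx(H_0)$ satisfies $v\circ L\pm v(r)z_1=0$. So $v(r)=0$, and then $v=0$. Theorem \ref{thm:slice} therefore applies. Countably many of these neighbourhoods cover the directions in question, and $\varepsilon$ is the same for all of them.
\end{proof}

\begin{corol}\label{cor:cos}
Let $F=A\cos2\pi z_1+B\cos2\pi z_2+C\cos2\pi z_3$, where $z_1,z_2,z_3$ now denote the coordinates, $ABC\ne0$ and $A\pm B\pm C\ne0$. The directions for which some level of $F$ has a chaotic trajectory form a set of Hausdorff dimension at most $2-\varepsilon$.
\end{corol}
\begin{proof}
We may assume that the direction is totally irrational. Translation by $(\frac12,\frac12,\frac12)$ changes the sign of $F$, so by Theorem \ref{thm:dyn} only the level $0$ can be chaotic. This level is regular. It has genus three if $|A|,|B|,|C|$ satisfy the triangle inequalities, and it consists of two tori otherwise. Theorem \ref{thm:main} applies in both cases.
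\end{proof}

\begin{rmq}
The conjecture for arbitrary surfaces is not settled here. The symmetry and the bound on the number of essential saddles are what produce the tree of Proposition \ref{prop:tree}, and the argument does not treat directions with six or more essential saddles. We have made no attempt to evaluate $\varepsilon$.
\end{rmq}

\end{document}
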